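# Non-isolated singularities of the Stefan problem have infinite codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the singular set of the one-phase Stefan problem in any dimension $n\ge2$. This set can have dimension $n-1$. We prove that the boundary temperatures for which some singular point fails to be isolated form a set of infinite codimension. Consequently, in a generic family with any finite number of parameters, *every* solution has locally finitely many singular points in space-time. The proof attaches a local algebra to each singular point, shows that a non-isolated point carries formal singular arcs of every order, and obstructs these arcs by boundary control.

## 1. Introduction

Our subject is the one-phase Stefan problem, written in obstacle form:

$$
\begin{cases}
\min\{\partial_tu-\Delta u+\chi_D-\theta_0,\ u\}=0&\text{in }\Omega\times(0,T),\\
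u(x,t)=\int_0^tg(x,s)\,ds&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=0 .
\end{cases}\tag{1.1}
$$

The container $\Omega\subset\mathbb R^n$, $n\geq2$, is a bounded smooth domain. The initial ice $D$ is either $\Omega$ itself, or an open set $D\Subset\Omega$ with $C^2$ boundary such that every component of $\overline\Omega\setminus D$ meets $\partial\Omega$. The initial temperature $\theta_0\ge0$ is bounded and vanishes in $D$. The boundary temperature $g$ belongs to
$$\mathcal U:=\{g\in C(\partial\Omega\times[0,T]):g>0\},$$
which carries the uniform norm. We denote the solution by $u^g$. In $D\times(0,T)$ it satisfies

$$\Delta u-\partial_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad \theta:=\partial_tu>0\ \text{ in }\{u>0\}.\tag{1.2}$$

When $D=\Omega$, this is the obstacle problem of optimal stopping for an obstacle with $\Delta\varphi\equiv-1$.

By Caffarelli's theorem [Caf77], the free boundary is smooth away from a closed set $\Sigma$ of singular points. The first structure theorems for $\Sigma$ are in [Bla06, LM15]. Figalli, Ros-Oton and Serra [FRS24] proved that $\Sigma$ has parabolic dimension at most $n-1$, and that almost every time is regular when $n\le3$. Colombo [Col25] reached $n=4$. Martínez and Ros-Oton [MR26] extended the dimension bound to Lipschitz right-hand sides.

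The bound $n-1$ is attained: in an annular container, a spherical shell of ice disappears along a whole sphere. Such examples look exceptional, and it is natural to ask how exceptional they are. For mean curvature flow, Daniels-Holgate, Hershkovits and Székelyhidi [DHS26] recently proved that a generic flow in $\mathbb R^3$, or a generic mean convex flow, has finitely many singularities. They asked what happens in generic families with several parameters. Families are harder, because one expects degenerate singularities of higher and higher order to become unavoidable as the number of parameters grows.

We answer this question for the Stefan problem, in every dimension and for any number of parameters. Fix continuous functions $h_1,h_2,\dots$ on $\partial\Omega\times[0,T]$ whose closed linear span contains $C_c^\infty(\partial\Omega\times(0,T))$. A *random perturbation* is a series $h=\sum a_ih_i$ whose coefficients are independent, have densities, and satisfy $\sum|a_i|\|h_i\|_\infty<\infty$ almost surely. With suitable choices, $h$ is as small as we like in $C^\infty$.

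**Theorem 1.1.** *Let $\mathcal P\subset\mathcal U$ be a $\sigma$-compact set of finite Hausdorff dimension, for instance a Lipschitz family with finitely many parameters. Let $h$ be a random perturbation. Then, almost surely, the following holds for **every** $g\in\mathcal P$ with $g+h>0$: for each $\delta>0$, the solution $u^{g+h}$ has only finitely many singular points in $\Omega\times[\delta,T-\delta]$.*

This follows from a deterministic statement. Let $\mathcal N\subset\mathcal U$ be the set of $g$ for which $u^g$ has a non-isolated singular point.

**Theorem 1.2.** *For every $N$, the set $\mathcal N$ is contained in a countable union of sets of the form*
$$\{g:\ \pi g=\Psi(g-\pi g,z)\ \text{ for some }z\in\mathbb R^{n+1}\}.\tag{1.3}$$
*Here $\pi$ is a continuous projection onto an $N$-dimensional space $F$ spanned by $N$ of the $h_i$, and $\Psi:\ker\pi\times\mathbb R^{n+1}\to F$ is Lipschitz.*

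A set of the form (1.3) has codimension at least $N-n-1$, so $\mathcal N$ has infinite codimension. Singular points themselves cannot be perturbed away, since the last point to melt is singular. We do not prove that the number of singular points is bounded uniformly over $\mathcal P$. Nor do we decide whether every solution has locally finitely many singular times.

### 1.1. The singular set

For a free boundary point $z=(x,t)$, let $u^{z,r}:=r^{-2}u(x+r\,\cdot,t+r^2\cdot)$. As $r\downarrow0$, this converges either to a half-space solution $\frac12(e\cdot x)_+^2$ or to a polynomial
$$p_z(x)=\tfrac12Ax\cdot x,\qquad A\ge0,\quad\operatorname{tr}A=1 .$$
The point is *regular* in the first case and *singular* in the second. We write $L=\ker A$, and $z\in\Sigma_m$ if $\dim L=m$.

Near a point of the *top stratum* $\Sigma_{n-1}$ the ice is a thin sheet, and $u$ has a cubic expansion [Col25]. In the *lower strata* $m\le n-2$ the ice concentrates on a set of zero capacity, and there is no polynomial expansion beyond order two [FRS24].

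### 1.2. Ideas of the proof

The model for Theorem 1.2 is Tougeron's theorem [Tou72] that smooth germs with a non-isolated critical point have infinite codimension. For the linear heat equation, genericity results follow from transversality [Dam95]. Neither applies here, since the melting time is not $C^2$ at any singular point [FRT25] and we only have Lipschitz bounds for the map $g\mapsto u^g$.

We replace Taylor expansions by the following object. Put a singular point at the origin, and consider the constant coefficient operators $P(\partial_x,\partial_t)$ for which $Pu$ grows at most almost quadratically in a backward region. The largest space of such operators that is closed under differentiation of symbols is dual, in the manner of Macaulay's inverse systems, to an ideal of polynomials. This ideal plays the role of the equations of $\Sigma$. We prove three things about it.

1. Nearby singular points satisfy these equations to infinite order. Hence a non-isolated point carries formal arcs of singular points.
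2. The ideal depends in a Lipschitz way on $g$ and on the point, on each piece of a countable partition.
3. Persistence of an arc of order $K$ imposes $K-1$ independent linear conditions on the variation of $g$.

In the lower strata, all of this rests on a new regularity estimate. At time $-\rho^2$ and within distance $\rho|\log\rho|$ of the origin, the free boundary is smooth at scale $\rho^{1+o(1)}$.

Several tools are borrowed. Lemma 2.2, and the use of a two-phase monotonicity formula in Lemma 2.5, go back to Caffarelli [Caf98]. Separating the two sides of a sheet in a region slightly wider than a parabola is an idea of [FRS24]. Controllability of the linearized equation is used to remove degenerate neck pinches in [Sze26, DHS26].

### 1.3. Organization of the paper

Section 2 fixes notation and recalls known results. Section 3 treats the regularity of the free boundary before a singular point. The local algebra is constructed in Section 4, and singular arcs in Section 5. Section 6 studies the linearized problem. The theorems are proved in Section 7.

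## 2. Notation and Preliminary Results

### 2.1. Notation and definitions

**Operators.** We write $\mathbf H=\Delta-\partial_t$, and $G(x,\tau)$ for the heat kernel. A *solution* is a function satisfying (1.2) in an open set. Its *water* is $\{u>0\}$ and its *ice* is $\{u=0\}$.

**Linearized solutions.** A *linearized solution* is a continuous function that is caloric in the water and vanishes on the ice. Examples are $\theta$ and the derivatives of $u$ along rigid motions. If $W$ is a linearized solution, or a difference of two solutions, then $W_\pm$ are subcaloric.

**Cylinders and norms.** We set $Q_r=B_r\times(-r^2,0]$, $\mathcal C_r=B_r\times(-r^2,r^2)$ and $\|w\|_r=\sup_{Q_r}|w|$. Translates are written $Q_r(z)$ and $\mathcal C_r(z)$. We write $x=(x',x_n)$. The norm $|z|$ is Euclidean, and $O(r^\infty)$ means $O(r^N)$ for all $N$.

### 2.2. Preliminary results

**Theorem 2.1.** *Let $u$ be a bounded solution and $z$ a free boundary point.*

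*(a) ([Caf77, CF79]; see [FRS24, §3].) The function $u$ is $C^{1,1}$ in $x$ and $C^1$ in $t$. In $\mathcal C_r(z)$ we have $u\le Cr^2$ and $\theta+(D^2u)_-\le C|\log r|^{-c}$. Also $\sup_{Q_r(\zeta)}u\ge cr^2$ for every $\zeta$ in the closure of the water. The constants are locally uniform.*

*(b) ([Caf77, KN77, CPS04].) There is $\varepsilon_0(n)>0$ with the following property. If $|u-\frac12(x_n)_+^2|\le\varepsilon_0$ in $\mathcal C_2$, then in $\mathcal C_1$ the water is $\{x_n>\eta(x',t)\}$. All derivatives of $\eta$, and of $u$ in the water, are bounded in terms of $n$ and their order.*

*(c) ([FRS24, §8], [MR26, Corollary 6.7].) If $z=(x,t)$ is singular, then $u(y,s)>0$ for all $(y,s)$ near $z$ with $s-t>|y-x|^{3/2}$.*

*(d) ([Col25, Theorem 4.3], with [FRS24, Lemmas 8.4 and 9.2].) If $0\in\Sigma_{n-1}$, then after a rotation $\|u-\frac12x_n^2-q\|_r\le Cr^{3+\beta}$ for some $\beta>0$. Here*
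$$q=|x_n|(cx_n^2-b)+x_n(c'x_n^2+a),\qquad b=-\alpha t+\tfrac12Bx'\cdot x',\quad\alpha>0,\quad B\ge0,$$
*and $a(x',t)$ is a polynomial, parabolically homogeneous of degree $2$.*

*(e) ([Caf93]; for the local form see [EP08].) For a unit vector $e$, translate $z$ to the origin, fix a spatial cut-off $\chi$, and let*
$$\Phi_e(r)=r^{-4}\prod_\pm\int_{-r^2}^0\int|\nabla(\chi(\partial_eu)_\pm)|^2\,G(x,-t)\,dx\,dt .$$
*Then $\Phi_e(r)\le(1+o(1))\Phi_e(r')+o(1)$ for $r\le r'$. The terms $o(1)$ tend to zero as $r'\to0$, locally uniformly in $u$ and $z$.*

We call $z$ *$r$-regular* if a rotation of $u^{z,r}$ satisfies the hypothesis of (b). By (c), if $X$ is a smooth spatial vector field and $c>0$, then

$$X\cdot\nabla u\ge c\,\theta\ \text{ near }z\quad\Longrightarrow\quad z\text{ is not singular}.\tag{2.1}$$

Indeed, $u$ would vanish along the forward integral curve of $(-X,c)$ starting at $z$.

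**Lemma 2.2.** *Let $u\le A\sigma^2$ in $\overline{Q_\sigma}$, and let $W$ be a linearized solution. Suppose that $W\ge-\kappa/(8nA)$ in $\overline{Q_\sigma}$, and that $W\ge\kappa>0$ where $u\ge\sigma^2/(8n)$. Then $W(0)\ge0$.*

*Proof.* The function $W+\frac{\kappa}{A\sigma^2}\big(\frac{|x|^2}{4n}-\frac t2-u\big)$ is caloric in the water. It is nonnegative on the ice and on the parabolic boundary of $Q_\sigma$. Apply the maximum principle. ∎

**Lemma 2.3.** *Let $0<\kappa\le\sigma/2$. If $u\le\frac12x_n^2-\kappa|x_n|+\frac{\kappa\sigma}{n+1}$ in $\overline{Q_\sigma}$, then $u(0)=0$.*

*Proof.* Let $\psi=\frac12x_n^2+\frac{\kappa}{(n+1)\sigma}(|x'|^2-t-nx_n^2)$. Then $\psi\ge0$, $\mathbf H\psi\le1$, and $\psi\ge u$ on the parabolic boundary. Hence $u\le\psi$. ∎

**Lemma 2.4.** *We have $|u^g-u^{g'}|\le T\|g-g'\|_\infty$. For $t>0$, the ice of $u^g$ at time $t$ is a compact subset of $D$, and every component of the water reaches $\partial\Omega$. The temperature $\theta$ is bounded and continuous in $\overline\Omega\times(0,T)$, equals $g$ on $\partial\Omega$, and is caloric and positive in the water.*

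*Proof.* Existence, comparison and the bounds $0\le\theta\le C$ are classical [Fri88]. Comparison gives the first claim.

In $\Omega\setminus\overline D$ the function $u$ is supercaloric, hence positive for $t>0$. By Hopf's lemma it is positive on $\partial D\cap\Omega$ too, because $\nabla u$ vanishes wherever $u$ does. If a component of the water at time $t$ were contained in $D$, then $u$ would be subcaloric in the cylinder below it with zero boundary values, which is impossible.

Finally, $\theta$ is caloric in the water and has boundary values $g$. It is therefore positive there, by the strong maximum principle. Continuity on the free boundary is Theorem 2.1(a). ∎

**Lemma 2.5.** *Let $u_k\to u$ be solutions. Let $z_k$ be free boundary points of $u_k$ converging to a singular point $z$ of $u$, and let $r_k\to0$. Along a subsequence, either $u_k^{z_k,r_k}\to p_z$, or $z_k$ is $cr_k$-regular for some fixed $c>0$.*

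*Proof.* By Theorem 2.1(a), a subsequence converges to a global solution $U$ that is convex and independent of time. If $\{U=0\}$ has interior, then it has positive density at $0$. So $0$ is a regular point of $U$, and the second alternative holds.

Otherwise $U=\frac12A'x\cdot x$ with $A'\ge0$ and $\operatorname{tr}A'=1$. Write $p_z=\frac12Ax\cdot x$. Apply Theorem 2.1(e) to $u_k$ at $z_k$, between the scales $r_k$ and $r'$. Let $k\to\infty$ and then $r'\to0$; the Hessians converge boundedly and almost everywhere. We get $|A'e|^4\le|Ae|^4$ for all $e$. Thus $A'^2\le A^2$, so $A'\le A$. The traces agree, so $A'=A$. ∎

If the $z_k$ are singular, only the first alternative can occur. In particular $p_{z_k}\to p_z$.

## 3. The free boundary before a singular point

Let $\mathcal S_0$ be the set of pairs $(g,z)$ with $z$ in a lower stratum of $u^g$. For $j\ge1$, let $\mathcal S_j$ be the set of pairs with $z$ in the top stratum for which Theorem 2.1(d) holds for $r\le1/j$ with $C=j$, $\beta=1/(2j)$, $\alpha\ge1/j$, and all coefficients of $q$ bounded by $j$. Every singular pair belongs to some $\mathcal S_j$.

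An *admissible sequence* is a convergent sequence $(g_k,z_k)\to(g,z)$ that lies, together with its limit, in a single $\mathcal S_j$. Constant sequences are allowed. We translate $z_k$ and $z$ to the origin and call the resulting solutions $u_k$ and $u$. The symbols $p$ and $L$ refer to the limit. Estimates are uniform for large $k$.

For $t<0$ close to $0$ we write $\rho=|t|^{1/2}$, and we set
$$\mathcal R_\lambda=\{(x,t):\ t<0,\ |x|<\lambda\rho|\log\rho|\},\qquad\lambda\ge1 .$$
Summing Gaussian bounds over dyadic values of $\rho$ gives:

$$\text{seen from }\mathcal R_\lambda,\text{ the lateral boundary of }\mathcal R_{2\lambda}\cap\{\rho<R\}\text{ has caloric measure }O(R^\infty).\tag{3.1}$$

**Lemma 3.1.** *Let $j\ge1$, and use the coordinates of Theorem 2.1(d) for $u_k$. For small $\rho$, the ice of $u_k$ contains $\mathcal R_\lambda\cap\{|x_n+a|\le b/2\}$. Consequently $u_k=v_k^++v_k^-$ in $\mathcal R_\lambda$, where $v_k^\pm=u_k\chi_{\{\pm(x_n+a)>0\}}$ are solutions. Every free boundary point of $v_k^\pm$ is $\rho/4$-regular.*

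*Proof.* Take a point $(y,-\rho^2)$ of that set, and let $\sigma=\rho^{1+\beta/4}$. In the cylinder $Q_\sigma$ based at this point, $a$ and $b$ vary by $o(\rho^2)$, and $b\ge\alpha\rho^2$. The expansion therefore gives
$$u_k\le\tfrac12(x_n-y_n)^2-\tfrac\alpha4\rho^2|x_n-y_n|+O(\rho^{3+\beta/2}).$$
Since $\rho^2\sigma\gg\rho^{3+\beta/2}$, Lemma 2.3 applies. The last claim holds because $v_k^\pm=\frac12(x_n)_\pm^2+o(\rho^2)$. ∎

A *model solution* is a caloric function if $j=0$. If $j\ge1$, it is a function that is caloric off $L$ and vanishes continuously on $L$. By Liouville's theorem, a model solution in $\{t<0\}$ with polynomial growth is a polynomial (on each side of $L$, if $j\geq1$).

**Lemma 3.2.** *Let $r_k\to0$. Let $W_k$ be linearized solutions for $u_k^{0,r_k}$, locally uniformly bounded in $\mathbb R^n\times(t_0,0]$. Then a subsequence converges, locally uniformly off $L$, to a model solution. If the limit is zero, the convergence is locally uniform everywhere. For $j=0$, the same holds for differences of two solutions that both converge to $p$.*

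*Proof.* The water exhausts the complement of $L$, so a subsequence converges there to a caloric function. If $j=0$, the set $L\times\mathbb R$ is removable for bounded caloric functions. If $j\ge1$, then $|W_k|$ is subcaloric and vanishes on a separating surface that converges to $L$. A half-space barrier then gives the boundary condition. The statement about zero limits is the mean value inequality for $|W_k|$. ∎

**Lemma 3.3.** *Let $j=0$ and $\delta,\varepsilon\in(0,\frac12)$. For small $r$, we have $\theta_k\ge r^\varepsilon$ on $O_r:=\overline{Q_r}\cap\{\operatorname{dist}(x,L)\ge\delta r\}$.*

*Proof.* Let $w_{\delta'}$ be caloric in $Q_1\cap\{\operatorname{dist}(x,L)>\delta'\}$. Take as boundary data a fixed nonzero continuous function with values in $[0,1]$, supported in the bottom face of $O_1$. As $\delta'\downarrow0$, the functions $w_{\delta'}$ increase to a function that is caloric across $L$. This limit is at least $2c_0>0$ in $Q_{1/2}$.

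Given $\kappa$, we can thus choose $\delta'$ so that $w_{\delta'}\ge c_0$ on $O_s$ for all $s\in[\kappa,\frac12]$. By Lemma 2.5 and the maximum principle, $\min_{O_{sr}}\theta_k\ge c_0\min_{O_r}\theta_k$ for these $s$ and all small $r$. Choose $\kappa$ with $\kappa^{\varepsilon/2}\le c_0$, and iterate from a fixed scale, where $\theta_k\to\theta>0$. ∎

**Proposition 3.4.** *Let $j=0$, $\lambda\ge1$ and $\vartheta\in(0,\frac14)$. For small $\rho$, every free boundary point of $u_k$ in $\mathcal R_\lambda$ is $r$-regular for some $r\ge\rho^{1+2\vartheta}$.*

*Proof.* Suppose this fails at points $\zeta_k=(y_k,-\rho_k^2)$ with $\rho_k\to0$. We drop the index $k$. Put $r_*=\rho^{1+\vartheta}$. By Lemma 2.5, the rescalings centred at $\zeta$ converge to $p$ along any sequence of scales $r\to0$ with $r\ge r_*$.

• *Step 1.* Let $w=u(\zeta+\cdot)-u$. For small $\varepsilon>0$, let
$$\omega(r)=\rho^{1-\varepsilon}r^{2-\varepsilon}+r_*^{1-\varepsilon}r^{1+\varepsilon}.$$
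We claim that $\|w\|_r\le C\omega(r)$ for all $r\le r_0$.

This holds for $r\le r_*$, because $\|w\|_r\le Cr^2$. It holds for $r$ of order one, because $|w|\le C|\zeta|$. If $\sup_r\|w\|_r/\omega(r)\to\infty$, we rescale at a maximizing radius and normalize. Lemma 3.2 yields a nonzero caloric function bounded by $\max\{R^{1+\varepsilon},R^{2-\varepsilon}\}$ in $Q_R$, for every $R>0$. There is no such function.

• *Step 2.* Let $f=y\cdot\nabla u-\rho^2\theta$. This is a linearized solution, and $w=\int_0^1f(s\zeta+\cdot)\,ds$. Put $R=\rho^{1-\vartheta/2}$, so that $|y|/R\to0$.

Let $r\ge R$ be small. On $Q_{2r}\cap\{\operatorname{dist}(x,L)\ge\delta r\}$, interior estimates give $|f-w|\le C_\delta(|y|/r)\|f\|_{4r}$. The rest of $Q_{2r}$ has relative measure at most $C\delta$. Fixing $\delta$ small, the mean value inequality for $|f|$ gives
$$\|f\|_r\le\tfrac1{32}\|f\|_{4r}+C\|w\|_{2r}.$$
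We have $\omega(4r)\le16\,\omega(r)$, and $|f|\le C|\zeta|$ at unit scale. Iterating, we get $\|f\|_R\le C\omega(R)\le C\rho^{2+\vartheta/4}$, provided $\varepsilon$ is small.

• *Step 3.* Lemma 3.3 bounds $\theta$ below by an arbitrarily small power of $R$ on the set where $u\ge cR^2$. So Lemma 2.2 applies to $\frac12\rho^2\theta+f$ at every point of $Q_{R/2}$. It gives
$$\tfrac12\rho^2\theta\le y\cdot\nabla u\quad\text{in }Q_{R/2}.$$
For a fixed large $k$, this implies $\|\theta\|_r=O(r)$ as $r\to0$, contradicting Lemma 3.3. ∎

In the top stratum we also need smooth approximations of the two sides. Fix $0\in\Sigma_{n-1}$. For small $R$, let $\bar u_R^\pm$ solve the obstacle problem in $B_{R|\log R|}\times(-R^2,R^2)$, with the time-independent data $v^\pm(\cdot,-R^2)$ on the parabolic boundary. These data are subsolutions, so $\bar u_R^\pm$ increases with time and satisfies (1.2).

**Lemma 3.5.** *(a) For each $\lambda$, we have $\bar u_R^\pm-v^\pm=O(R^\infty)$ in $\mathcal R_\lambda\cap\{t\ge-R^2,\ |x|\le\frac12R|\log R|\}$.*

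*(b) In $\mathcal C_{R/8}$, the free boundary of $\bar u_R^\pm$ is a graph $x_n=\eta_R^\pm(x',t)$. All derivatives of $\eta_R^\pm$, and of $\bar u_R^\pm$ in the water, are bounded independently of $R$.*

*(c) There are formal power series $\hat\eta^\pm$ such that each Taylor coefficient of $\eta_R^\pm$ at $0$ differs from that of $\hat\eta^\pm$ by $O(R^\infty)$. Up to terms of parabolic degree at least $3$, $\hat\eta^\pm=-a\pm b$.*

*Proof.* The function $|\bar u_R^\pm-v^\pm|$ is subcaloric and vanishes at $t=-R^2$. So (a) follows from (3.1).

By comparison, $\bar u_R^\pm=\frac12(x_n)_\pm^2+o(R^2)$. Hence Theorem 2.1(b) applies at scale $R/2$. If $R/2\le R'\le R$, then (a) and the Gaussian bound give $\bar u_R^\pm-\bar u_{R'}^\pm=O(R^\infty)$ in $\mathcal C_{R'}$. By nondegeneracy and interpolation, the graphs and all the derivatives also differ by $O(R^\infty)$ in $\mathcal C_{R/8}$. Summing over dyadic scales proves (b) and the existence of $\hat\eta^\pm$. The leading terms are read off from (a) and Theorem 2.1(d). ∎

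## 4. The local algebra of a singular point

An *end* of a singular point is $u$ itself if $j=0$, and either of $v^\pm$ if $j\ge1$. Along an admissible sequence, $v_k$ and $v$ denote corresponding ends. We also fix numbers $d_k\ge0$ tending to zero.

**The symbol $\lesssim$.** We write $A_k\lesssim B_k$ if, for all $\lambda,\Lambda\ge1$ and $\varepsilon>0$, there are $C,r_0>0$ such that
$$A_k\le C\rho^{-\varepsilon}B_k\quad\text{in }\mathcal R_\lambda\cap\{d_k^\Lambda\le\rho\le r_0\},\ \text{for all large }k .$$
A single function $W$, defined in the water of an end, is *good* if $|W|\lesssim\rho^2$. In this case there is no lower restriction on $\rho$.

**Weighted norms.** Let $|f|_l=\sum_{|\alpha|+2i\le l}\rho^{|\alpha|+2i}|\partial_x^\alpha\partial_t^if|$. By Lemma 3.1 and Proposition 3.4, the free boundary of an end is smooth at scale $\rho^{1+o(1)}$, and $|v_k|_l\lesssim\rho^2$ in the water for every $l$. We extend $v_k$ smoothly from the water to a neighbourhood of width $\rho^{1+o(1)}$, with the same bounds, and call the extension $\tilde v_k$.

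Interpolation at that scale gives the following, for $X=\rho^{-N}$ or $X=d_k^{-N}$:

$$|f|\lesssim A_k\rho^2\ \text{ and }\ |f|_l\lesssim XA_k\rho^2\ \ \forall l\quad\Longrightarrow\quad|f|_l\lesssim X^\varepsilon A_k\rho^2\ \ \forall l,\ \forall\varepsilon>0.\tag{4.1}$$

When $X=\rho^{-N}$, the factor $X^\varepsilon$ is absorbed by $\lesssim$.

**Lemma 4.1.** *Let $W_k$ be continuous in the closure of the water of $v_k$ and smooth inside. Suppose that, for some $N$,*
$$|W_k|\lesssim\rho^{-N},\qquad|\mathbf HW_k|\lesssim1\ \text{ in the water},\qquad|W_k|\lesssim\rho^2\ \text{ on the free boundary}.$$
*Suppose also that either $d_k>0$ and $|W_k|\lesssim d_k^{-N}\rho^2$, or $d_k=0$ and each $W_k$ is good. Then $|W_k|\lesssim\rho^2$.*

*The same conclusion holds for $W_k=(v_k-v)/d_k$, provided $|W_k|\lesssim\rho^{-N}$.*

*Proof.* Fix $\lambda,\Lambda$ and a small $\varepsilon$, and put $\mu=2-2\varepsilon$. We use the hypotheses in $\mathcal R_{2\lambda}$, with loss $\rho^{-\varepsilon}$, for $\rho\ge\rho_k:=d_k^{\Lambda+2N/\varepsilon}$. Let
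$$I_k(r)^2=\int W_k(x,-r^2)^2\,G(x,r^2)\,dx,$$
where the integral is taken over the slice of $\mathcal R_{2\lambda}$.

Let $(x,t)\in\mathcal R_\lambda$ and $R=|x|+\rho$. Apply the maximum principle in $\mathcal R_{2\lambda}$, starting at time $-4R^2$. The initial term is at most $CI_k(2R)$, by Cauchy–Schwarz. The source and the free boundary contribute $CR^{2-\varepsilon}$. The lateral boundary is negligible by (3.1), since $R\le\rho^{1/2}$. Thus

$$|W_k(x,t)|\le CI_k(2R)+CR^{2-\varepsilon}.\tag{4.2}$$

It therefore suffices to bound $M_k=\sup_{\rho_k<r\le r_0}r^{-\mu}I_k(r)$. The quantity $r^{-\mu}I_k(r)$ is bounded for $r$ of order one. If $d_k>0$, it is also bounded for $r\le d_k^{N/\varepsilon}$. If $d_k=0$, we know that $M_k$ is finite. So if $M_k\to\infty$, the supremum is nearly attained at radii $r_k\to0$ with $\rho_k/r_k\to0$.

By (4.2), the functions $W_k(r_kx,r_k^2t)/(M_kr_k^\mu)$ are bounded by $C(|x|+\rho)^\mu$. Their sources and their free boundary values tend to zero. As in Lemma 3.2, they converge to a model solution. Since $1<\mu<2$, this limit is zero. By dominated convergence $I_k(r_k)=o(M_kr_k^\mu)$, the part of the integral outside $\mathcal R_\lambda$ being $O(r_k^\infty)$. This is a contradiction.

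For $(v_k-v)/d_k$ the proof is the same. Its absolute value is subcaloric, it is caloric in the common water, and $|v_k-v|\lesssim\rho^2$. ∎

**Lemma 4.2.** *Let $d_k=\|g_k-g\|_\infty+|z_k-z|>0$, and let $\varphi_k=\tilde v_k-v$ in the water of $v$. Then, for all $l$ and $N$,*
$$|\varphi_k|_l\lesssim d_k\rho^2,\qquad|\mathbf H\varphi_k|_l\lesssim d_k^N .$$

*Proof.* We have $|u_k-u|\le Cd_k$. If $j\ge1$ and $\rho\ge d_k^{1/9}$, nondegeneracy shows that the middle surface $\{x_n+a=0\}$ of $u$ lies in the ice of $u_k$. Then $|v_k-v|\le Cd_k$ as well. For smaller $\rho$, we have $|v_k-v|\lesssim\rho^2\le d_k\rho^{-7}$. In all cases Lemma 4.1 gives $|v_k-v|\lesssim d_k\rho^2$.

By nondegeneracy, the two free boundaries are at distance $\lesssim d_k^{1/2}\rho$. So $\varphi_k$ is well defined and $|\varphi_k|\lesssim d_k\rho^2$. The function $\mathbf H\varphi_k$ is supported in the layer between the free boundaries, and it vanishes to infinite order on one of them. This proves the second bound.

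By (4.1), $|\varphi_k|_l\lesssim d_k^{1-\varepsilon}\rho^2$. Hence the free boundaries are in fact at distance $\lesssim d_k^{1-\varepsilon}\rho$. Since $\tilde v_k$ vanishes to second order on its own free boundary, the boundary values of $\varphi_k$ are $\lesssim d_k^{2-2\varepsilon}\rho^2$. By interpolation they are $\lesssim d_k^{3/2}\rho^2$ in every weighted norm along the boundary. Boundary Schauder estimates at scale $\rho^{1+o(1)}$ give the first bound. ∎

Fix $K\ge2$. Let $\mathfrak m$ be the ideal of polynomials on $\mathbb R^{n+1}$ that vanish at $0$. In the rest of the paper, degrees of polynomials and operators are ordinary degrees, unless we call them parabolic.

**Lemma 4.3.** *Let $\zeta$ be a free boundary point of $v$, with spatial unit normal $\nu$. There are $q$-linear forms $M_q$, $2\le q\le K$, in the derivatives $\partial_\nu^lf_i(\zeta)$ with $l\le K+1$, having the following properties.*

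*(a) Their coefficients are universal polynomials in the $\partial_\nu^lv(\zeta)$, and $|M_q(f_1,\dots,f_q)|\lesssim\rho^{2-2q}\prod_i|f_i|_{K+1}$.*

*(b) $\big|\varphi_k(\zeta)-\sum_qM_q(\varphi_k,\dots,\varphi_k)\big|\lesssim d_k^{K+1}\rho^2$.*

*(c) Let $\varphi^z=\sum_{0<|\alpha|\le K}z^\alpha\partial^\alpha v/\alpha!$. The polynomial $z\mapsto\varphi^z(\zeta)-\sum_qM_q(\varphi^z,\dots,\varphi^z)$ belongs to $\mathfrak m^{K+1}$.*

*Proof.* Let $\mathfrak c(a_0,\dots,a_{K+1})$ be the critical value near $\sigma=0$ of $\sum a_l\sigma^l/l!$. It is analytic near the jet $(0,0,1,\dots)$ of $\tilde v(\zeta+\sigma\nu)$. At that jet it vanishes and has differential $da_0$. We define $-M_q$ to be its Taylor term of order $q$. Scaling gives (a).

On the same line, $\tilde v_k$ has a double zero at distance $\lesssim d_k\rho$ from $\zeta$. So the value of $\mathfrak c$ at the jet of $\tilde v_k$ is $\lesssim d_k^{K+1}\rho^2$, which gives (b). The same argument, applied to $\tilde v(z+\cdot)$ as $z\to0$, gives (c). ∎

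We pair a constant coefficient operator $P$ with a polynomial $Q$ by $\langle P,Q\rangle=(PQ)(0)$. The *derivatives* $P^{(\beta)}$ of $P$ are defined by $\langle P^{(\beta)},Q\rangle=\langle P,z^\beta Q\rangle$.

Let $P$ have degree at most $K$ and no constant term. Pairing it with the polynomial in Lemma 4.3(c), we obtain

$$Pv(\zeta)=\sum_{q=2}^K\ \sum_{\alpha_1,\dots,\alpha_q\ne0}\frac{\langle P,z^{\alpha_1+\dots+\alpha_q}\rangle}{\alpha_1!\cdots\alpha_q!}\,M_q(\partial^{\alpha_1}v,\dots,\partial^{\alpha_q}v).\tag{4.3}$$

Let $\mathcal D_P$ be the span of the $P^{(\beta)}$ with $\beta\ne0$, with their constant terms removed. If we fix all indices but one in (4.3), the sum over the remaining index produces an element of $\mathcal D_P$. So the $q$-th term of (4.3) is $M_q$ evaluated on a tensor in $(\mathcal D_Pv)^{\otimes q}$, and the underlying tensor of operators depends linearly on $P$.

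**Definition 4.4.** Let $\mathcal T_K(v)$ be the space of operators $P$ of degree at most $K$ such that $P^{(\beta)}v$ is good for every $\beta$, including $\beta=0$. Let $\mathcal I_K(v)$ be its annihilator.

The space $\mathcal T_K(v)$ contains the constants and is closed under derivatives. Hence $\mathcal I_K(v)$ is an ideal with $\mathfrak m^{K+1}\subset\mathcal I_K(v)\subset\mathfrak m$. By (4.1), $|Pv|_l\lesssim\rho^2$ for all $P\in\mathcal T_K(v)$ and all $l$.

**Proposition 4.5.** *Let $d_k$ be as in Lemma 4.2, and suppose that $\dim\mathcal T_i(v_k)=\dim\mathcal T_i(v)$ for all $i\le K$. Then $\mathcal T_K(v_k)$ is at distance $O(d_k)$ from $\mathcal T_K(v)$ in the Grassmannian. Moreover, if $P_k\in\mathcal T_K(v_k)$, $P\in\mathcal T_K(v)$ and $|P_k-P|\le Cd_k$, then*
$$|P_k\tilde v_k-Pv|\lesssim d_k\rho^2.$$

*Proof.* • *Step 1.* We claim that if $P_k\in\mathcal T_K(v_k)$ is bounded, then $|P_kv_k|_l\lesssim\rho^2$ uniformly in $k$, with no lower restriction on $\rho$. We argue by induction on the degree. Formula (4.3) bounds the free boundary values. Lemma 4.1, with $0$ in place of $d_k$, and (4.1) then complete the inductive step.

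Passing to the limit, every limit of such $P_k$ lies in $\mathcal T_K(v)$. As the dimensions agree, $\mathcal T_i(v_k)\to\mathcal T_i(v)$ for each $i\le K$.

• *Step 2.* Choose a basis $1,P_1,P_2,\dots$ of $\mathcal T_K(v)$ that is adapted to the filtration by degree, with no constant terms in the $P_\iota$. For each $i$, fix a complement of $\mathcal T_i(v)$ among the operators of degree at most $i$, consisting of operators without constant term. If $P_\iota$ has degree $i$, let $P_{\iota,k}\in\mathcal T_i(v_k)$ be the element with $P_{\iota,k}-P_\iota$ in that complement. Set
$$D_k=d_k+\sum_\iota|P_{\iota,k}-P_\iota|,\qquad W_{\iota,k}=\frac{P_{\iota,k}\tilde v_k-P_\iota v}{D_k}.$$
We show, by induction on the degree, that $|W_{\iota,k}|_l\lesssim\rho^2$ in the water of $v$.

Lemma 4.2 gives $|W_{\iota,k}|_l\lesssim\rho^{-2K}$ and $|\mathbf HW_{\iota,k}|\lesssim1$. Step 1, extended to the thin layer by Taylor's formula, gives $|W_{\iota,k}|\lesssim d_k^{-1}\rho^2$.

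Let $\zeta$ be a free boundary point of $v$. By Lemma 4.2, $v_k$ has a free boundary point $\zeta_k$ at the same time, with $|\zeta_k-\zeta|\lesssim d_k\rho$ and $|\nu_k-\nu|\lesssim d_k$. Write (4.3) for $v$ at $\zeta$ and for $v_k$ at $\zeta_k$, and expand the tensors in the two bases. Only basis elements of lower degree appear, and the coefficients differ by $O(D_k)$. Subtracting and using the inductive hypothesis, we get $|W_{\iota,k}(\zeta)|\lesssim\rho^2$. Lemma 4.1, for the constant sequence $v$, and (4.1) complete the induction.

• *Step 3.* It remains to prove that $D_k\le Cd_k$. Otherwise, along a subsequence, $d_k/D_k\to0$ and $(P_{\iota,k}-P_\iota)/D_k\to\dot P_\iota$, with the $\dot P_\iota$ not all zero. By Step 2 and Lemma 4.2, each $\dot P_\iota v$ is good.

Choose $\iota$ with $\dot P_\iota\ne0$ and $P_\iota$ of minimal degree. The basis elements of lower degree move by $o(D_k)$. So, for $\beta\neq0$, the operator $P_{\iota,k}^{(\beta)}$ is within $o(D_k)$ of $\mathcal T_K(v)$. It follows that $\dot P_\iota^{(\beta)}\in\mathcal T_K(v)$. Therefore $\dot P_\iota\in\mathcal T_K(v)$. But $\dot P_\iota$ also lies in the chosen complement, a contradiction. ∎

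**Lemma 4.6.** *In the top stratum, all Taylor coefficients in $(y',\tau)$ of $v^\pm\big((y',\hat\eta^\pm(y',\tau),\tau)+\cdot\big)$ are good. Moreover,*
$$\mathcal I_K(v^\pm)=(x_n-\hat\eta^\pm)+\mathfrak m^{K+1}.$$

*Proof.* At time $-\rho^2$, use Lemma 3.5 with $R=\rho^{1/2}$. By interpolation, replacing $v^\pm$ and $\hat\eta^\pm$ by $\bar u_R^\pm$ and $\eta_R^\pm$ changes each coefficient by $O(\rho^\infty)$. The function $\bar u_R^\pm$ is uniformly smooth in its water and vanishes to second order along its graph. This proves the first claim, and hence the inclusion $\subset$.

Since $\partial_nv^\pm$ is not good, some element of $\mathcal I_K(v^\pm)$ has a nonzero linear part. Modulo $\mathfrak m^{K+1}$, that element is a unit times $x_n-\hat\eta^\pm$. ∎

## 5. Non-isolated points carry singular arcs

In the lower strata, let $\mathcal J_K=\mathcal I_K(u)+\mathfrak m^K$. In the top stratum, let $\mathcal J_K$ be generated by $\mathfrak m^K$, by $\mathcal I_K(v^\pm)$, and by the $2\times2$ minors of $(\nabla_xQ^+,\nabla_xQ^-)$ with $Q^\pm\in\mathcal I_K(v^\pm)$. Writing $\hat\eta=\hat\eta^+-\hat\eta^-$, Lemma 4.6 shows that in the top stratum

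$$\mathcal J_K=(x_n-\hat\eta^+,\ \hat\eta,\ \nabla'\hat\eta)+\mathfrak m^K.\tag{5.1}$$

**Proposition 5.1.** *Let $0$ and $z_k\ne0$ be singular points of $u^g$ with $z_k\to0$. Then $Q(z_k)=O(|z_k|^K)$ for every $Q\in\mathcal J_K$.*

*Proof in the lower strata.* By Lemma 2.5, the sequence $(g,z_k)$ is admissible. Here $v=u$, $v_k=u(z_k+\cdot)$ and $d_k=|z_k|$.

Complete a basis $1,P_\iota$ of $\mathcal T_K(u)$ by operators $P'_l$ to a basis of the operators of degree at most $K$. We take the $P_\iota$ and $P_l'$ without constant term. Let $1,b_\iota,Q_l$ be the dual basis of polynomials. Then the $Q_l$ span $\mathcal I_K(u)$ modulo $\mathfrak m^{K+1}$, and
$$\varphi^z=\psi^z+\sum_lQ_l(z)P'_lu,\qquad\text{where }\ \psi^z:=\sum_\iota b_\iota(z)P_\iota u .$$
Suppose that $D_k:=\max_l|Q_l(z_k)|\gg d_k^K$ along a subsequence, and let $E_k=\varphi_k-\psi^{z_k}$.

We have $|E_k|_l\lesssim d_k\rho^2$ and $|\mathbf HE_k|\lesssim d_k^N$ for all $l$ and $N$. We also have $|E_k|\lesssim D_k\rho^{-C}$. For $\rho\ge d_k^{1/4}$ this is Taylor's formula, and for smaller $\rho$ it is trivial.

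By Lemma 4.3(c), the polynomial $z\mapsto\psi^z(\zeta)-\sum_qM_q(\psi^z,\dots,\psi^z)$ lies in $\mathcal I_K(u)$. Its coefficients are $\lesssim\rho^2$, so its value at $z_k$ is $\lesssim D_k\rho^2$. Subtracting this from Lemma 4.3(b), we find
$$|E_k|\lesssim D_k\rho^2+d_k|E_k|_{K+1}\quad\text{on the free boundary}.$$

Suppose now that $|E_k|\lesssim A_k\rho^2$ for some numbers $A_k\ge D_k$. By (4.1), $|E_k|_{K+1}\lesssim d_k^{-1/2}A_k\rho^2$. Lemma 4.1 then gives $|E_k|\lesssim(D_k+d_k^{1/2}A_k)\rho^2$. Starting from $A_k=Cd_k$ and repeating this $2K$ times, we arrive at $|E_k|\lesssim D_k\rho^2$.

Along a subsequence, $E_k/D_k\to P'u$ in the water, where $P'=\sum_l\lim_k(Q_l(z_k)/D_k)\,P'_l$ is nonzero. Hence $P'u$ is good. For $Q\in\mathcal I_K(u)$ we have $\langle P',Q\rangle=\lim Q(z_k)/D_k$. Therefore, for $\beta\ne0$,
$$\langle P'^{(\beta)},Q\rangle=\lim z_k^\beta\,Q(z_k)/D_k=0 .$$
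So all these derivatives lie in $\mathcal T_K(u)$, and then so does $P'$. This contradicts the choice of the $P_l'$. ∎

*Proof in the top stratum.* Now the points $z_k$ may lie in any stratum. Write $d=|z_k|$ and $z_k'=(x_k',t_k)$. Let $\bar u^\pm$ and $\eta^\pm$ be given by Lemma 3.5 with $R=d^{1/8}$. Set $S=\bar u^++\bar u^-$ and $\eta=\eta^+-\eta^-$.

• *Step 1: comparison with two sheets.* Let $R'=d^{1/4}$, and work in $B_{R'|\log R'|}\times(-R'^2,R'^2)$. On the bottom face, $u-S=O(d^\infty)$. Where $S>u$ we have $\mathbf H(S-u)\ge0$. Where $u>S$ we have $\mathbf H(u-S)\ge-\chi_O$, where $O=\{\eta^+<x_n<\eta^-\}$ is the overlap of the two waters. Consequently, in $\mathcal C_{R'}$,

$$-O(d^\infty)\le u-S\le O(d^\infty)+(\text{heat potential of }\chi_O).\tag{5.2}$$

The first inequality shows that $\eta^-(z_k')-O(d^\infty)\le x_{k,n}\le\eta^+(z_k')+O(d^\infty)$. By (5.1) and Lemma 3.5, it is therefore enough to show that
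$$\ell:=|\eta(z_k')|^{1/2}+|\nabla'\eta(z_k')|$$
is at most $d^K$ for large $k$. Suppose instead that $\ell\ge d^K$ along a subsequence. Note that $\ell\le Cd^{1/2}$.

• *Step 2: blow-up.* Centre the coordinates at the point of the upper sheet above $z_k'$, with $e_n$ normal to that sheet, and rescale by $\ell$. The rescaled points $z_k$ tend to $0$. Write the rescaled solution as $U_k=\frac12x_n^2+\ell w_k$. Then $w_k$ is supercaloric.

Along a subsequence,
$$\ell^{-2}\eta\big(z_k'+(\ell x',\ell^2t)\big)\to2\mathfrak b,\qquad\mathfrak b=-\alpha t+\Gamma(x').$$
Here $\Gamma$ is a quadratic polynomial with $D^2\Gamma=B\ge0$ and $(\Gamma(0),\nabla\Gamma(0))\ne0$. By Taylor's formula, the analogue of $w_k$ for $S$ converges locally uniformly to
$$w_0=-|x_n|\,\mathfrak b+c|x_n|^3+\psi,$$
where $\psi$ is a caloric polynomial, odd in $x_n$, of parabolic degree at most $3$.

In the cylinder of Step 1 we have $\partial_t\eta\le-c$ and $D^2\eta\ge-d^{1/5}$. So at the rescaled time $-s\ll-1$, the overlap lies in the set $|x'|\ge c\min\{s,\,d^{-1/10}\sqrt s\}$. Its Gaussian weight is thus at most $Ce^{-cs}+O(d^\infty)$, and we may pass to the limit in (5.2). Locally uniformly,
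$$w_0-o(1)\le w_k\le w_0+\Pi+o(1),$$
where, with $G'$ the heat kernel of $\mathbb R^{n-1}$,
$$\Pi(x',t)=\int_{-\infty}^t\int_{\mathbb R^{n-1}}\frac{2\,\mathfrak b_-(y,\tau)}{\sqrt{4\pi(t-\tau)}}\,G'(x'-y,t-\tau)\,dy\,d\tau .$$
Since $\Gamma\ge-C(1+|x'|)$, the function $\Pi$ has polynomial growth. As $t\to-\infty$, it tends to zero locally uniformly, and so do its averages against $G(x_0-\cdot,t_0-t)$ for fixed $(x_0,t_0)$.

On compact sets, the ice of $U_k$ lies in $\{|x_n|\le C\sqrt\ell\}$. So we may assume that $w_k\to w$ smoothly off $\{x_n=0\}$, with $w_0\le w\le w_0+\Pi$. There are three cases.

• *Step 3: $\Gamma(0)<0$.* Apply the mean value inequality to $w_k$ on a small heat ball at $z_k$. In the limit, $\psi$ averages to $\psi(0)=0$, while $w_0-\psi>0$ off $\{x_n=0\}$. So $w_k(z_k)>0$ for large $k$. This contradicts $U_k(z_k)=0$.

• *Step 4: $\Gamma(0)>0$ and $\nabla\Gamma(0)=0$.* By convexity $\Gamma\geq\Gamma(0)$, so $\Pi=0$ for $t\le\Gamma(0)/\alpha$. Hence $w_k\to w_0$ uniformly near $0$. Apply Lemma 2.3 as in Lemma 3.1, now with a small fixed $\sigma$ and with $\kappa=\ell\,\Gamma(0)/4$. It shows that a slab of ice of positive thickness separates the two sides near $0$. Each side is a solution close to a half-space solution. By Theorem 2.1(b), $z_k$ is regular, a contradiction.

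• *Step 5: $\nabla\Gamma(0)\ne0$.* Choose an eigenvector $e_1$ of $B$ with $\partial_1\Gamma(0)>0$. The derivative $\partial_1\Gamma$ depends only on $x_1$, and it is positive for $|x_1|<\lambda_0$, say. For $|\lambda|<\lambda_0$, let $\varsigma$ be the reflection across $\{x_1=\lambda\}$, and put
$$E_k=(w_k-\psi)-(w_k-\psi)\circ\varsigma .$$
This function is subcaloric where $U_k>0$. Where $U_k=0$, we have $E_k\le C|x_n|\le C\sqrt\ell$ on compact sets. So, for each $\varepsilon>0$, the function $(E_k-\varepsilon)_+\chi_{\{x_1>\lambda\}}$ is subcaloric on any given bounded set once $k$ is large. The limit $E_+\chi_{\{x_1>\lambda\}}$ is therefore subcaloric in $\mathbb R^{n+1}$.

For $w_0$, the corresponding difference is $-2|x_n|(x_1-\lambda)\,\partial_1\Gamma(\lambda)$, which is nonpositive for $x_1>\lambda$. Hence $E_+\le\Pi$ there. Sending the initial time to $-\infty$, we conclude that $E_+\chi_{\{x_1>\lambda\}}\equiv0$. Thus
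$$W:=-\partial_1(w-\psi)\ge0\quad\text{in }\{|x_1|<\lambda_0,\ x_n\ne0\}.$$
The function $W$ is caloric in this set and tends to $|x_n|\partial_1\Gamma>0$ as $t\to-\infty$. So $W>0$ there.

Write $\partial_1\psi=x_n(c_0+\mathbf c\cdot x')$ with $\mathbf c\in\mathbb R^{n-1}$. The field
$$X_k=-e_1+\ell\big((c_0+\mathbf c\cdot x')e_n-x_n\mathbf c\big)$$
generates rigid motions. So $W_k=\ell^{-1}X_k\cdot\nabla U_k$ is a linearized solution, and $W_k\to W$ off $\{x_n=0\}$.

Since $w_k\mathbf Hw_k\ge0$, Caccioppoli's inequality bounds $W_k$ in $L^2_{\rm loc}$. Hence the subcaloric functions $(W_k)_-$ tend to zero uniformly near $0$. The functions $\partial_tw_k$ are nonnegative, subcaloric and bounded in $L^1_{\rm loc}$, so they are locally bounded.

For a small fixed $c>0$ and large $k$, Lemma 2.2 now applies to $W_k-c\,\partial_tw_k$ at every point near $0$. It gives $X_k\cdot\nabla U_k\ge c\,\partial_tU_k$ near $z_k$. This contradicts (2.1). ∎

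A *singular arc of order $K$* is a polynomial curve $\gamma(s)=s^m\xi+\dots$ in $\mathbb R^n$, with $m\ge1$, $|\xi|=1$ and degree at most $mK$, such that
$$Q(\gamma(s),0)=O(s^{mK})\qquad\text{for all }Q\in\mathcal J_K .$$
For $i<mK$, let $P_i^\gamma f$ be the coefficient of $s^i$ in $f((\gamma(s),0)+\cdot)$. Then $P_i^\gamma\in\mathcal T_K(v)$ for each end $v$.

**Corollary 5.2.** *A non-isolated singular point has singular arcs of every order $K\geq2$.*

*Proof.* Let $Q_l$ generate $\mathcal J_K$. By Proposition 5.1, the semialgebraic set $\{z\ne0:|Q_l(z)|\le C|z|^K\ \forall l\}$ accumulates at $0$. The curve selection lemma [BCR98] gives a nonconstant analytic curve $(\gamma(s),\tau(s))$, vanishing to some order $m\geq1$ at $s=0$, along which every $Q\in\mathcal J_K$ is $O(s^{mK})$. It suffices to show that $\tau=O(s^{mK})$. We can then discard $\tau$, rescale $s$ and truncate.

In the top stratum, we differentiate $\hat\eta$ along the curve and use (5.1) and $\partial_t\hat\eta(0)=-2\alpha\ne0$.

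In the lower strata, the coefficients of $u((\gamma,\tau)(s)+\cdot)$ of order less than $mK$ are good. Their spatial gradients are $\lesssim\rho$. Differentiating in $s$, we see that the coefficients of $\tau'(s)\,\theta((\gamma,\tau)(s)+\cdot)$ of order less than $mK-1$ are $\lesssim\rho$. If one of these coefficients of $\tau'$ were nonzero, the first such would give $\theta\lesssim\rho$. This contradicts Lemma 3.3. ∎

## 6. The linearized problem

Fix $g\in\mathcal U$ and let $u=u^g$.

**Lemma 6.1.** *For each continuous $h$ there is a unique linearized solution $V_h$ in $\overline\Omega\times[0,T)$ with zero initial data and boundary values $\int_0^th$. It satisfies $|V_h|\le T\|h\|_\infty$. If $d_k\downarrow0$ and $(g_k-g)/d_k\to h$, then $(u^{g_k}-u)/d_k\to V_h$ locally smoothly in the water inside $D\times(0,T)$.*

*Proof.* The function $t\theta$ is supercaloric in the water. By the maximum principle,
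$$u-u^{g_k}\le\|g_k-g\|_\infty\,t\theta/\min g,$$
and the same holds with $g$ and $g_k$ exchanged. The difference quotients are eventually caloric on each compact subset of the water. Every subsequential limit has the stated boundary values and is bounded by $Ct\theta$. So it vanishes continuously on the ice and at $t=0$. The maximum principle gives uniqueness and the bound. ∎

**Lemma 6.2.** *Let $s\in(0,T)$ and $\Omega_s=\{x\in\Omega:u(x,s)>0\}$. The functions $V_{\partial_tH}(\cdot,s)$, with $H\in C_c^\infty(\partial\Omega\times(0,s))$, are dense in $C_0(\Omega_s)$.*

*Proof.* Let $\mu$ be a finite measure on $\Omega_s$ that annihilates them. Let $O$ be the union of the water and $(\mathbb R^n\setminus\Omega)\times(0,s)$. This set is open.

For $\phi\in C_c^\infty(O)$, let $H$ be its restriction to $\partial\Omega\times(0,T)$. Applying the maximum principle to $\phi-V_{\partial_tH}$ in the water gives
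$$\Big|\int\phi(\cdot,s)\,d\mu\Big|\le C\max_{\overline\Omega\times[0,s]}|\mathbf H\phi| .$$
By the Hahn–Banach and Riesz theorems, there is a finite measure $\mu'$ on $\overline\Omega\times[0,s]$ such that $\int\phi(\cdot,s)\,d\mu=\int\mathbf H\phi\,d\mu'$ for all such $\phi$.

In $O\cap\{t<s\}$, the measure $\mu'$ solves the backward heat equation. It is therefore a smooth function, analytic in $x$. It vanishes outside $\overline\Omega$, and by Lemma 2.4 each component of each time slice of $O$ meets the exterior of $\overline\Omega$. Hence $\mu'=0$ in $O\cap\{t<s\}$.

Now take $\phi=\phi_0(x)\kappa(t)$, with $\phi_0\in C_c^\infty(\Omega_s)$ and $\kappa$ supported near $s$. The choice $\kappa(s)=0$, $\kappa'(s)=1$ shows that $\mu'=0$ on $\Omega_s\times\{s\}$. The choice $\kappa(s)=1$ then gives $\mu=0$. ∎

From now on, fix a singular point of $u$ and translate it to the origin.

**Lemma 6.3.** *Let $\mu>0$ be a non-integer. There are $C,r_0>0$ such that every linearized solution with $\|V\|_r=O(r^\mu)$ satisfies*
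$$\|V\|_r\le C(r/r')^\mu\|V\|_{r'}\qquad\text{for }r\le r'\le r_0 .$$

*Proof.* Otherwise, take a sequence of counterexamples. Rescale each one at a radius where $r^{-\mu}\|V\|_r$ nearly attains its supremum over $(0,r']$, and normalize. Lemma 3.2 gives a nonzero model solution bounded by $CR^\mu$ in $Q_R$ for all $R>0$. There is none. ∎

Let $\mathcal Y$ be the linear span of the $h_i$, and let $\mathcal Y_\mu=\{h\in\mathcal Y:\|V_h\|_r=O(r^\mu)\}$. Let $\mathcal H_d$ be the space of model solutions that are polynomial (on each side) and parabolically homogeneous of degree $d$.

**Lemma 6.4.** *For non-integer $\mu>0$, the codimension of $\mathcal Y_\mu$ in $\mathcal Y$ is at least $N_\mu:=\sum_{d<\mu}\dim\mathcal H_d$.*

*Proof.* For $\phi\in C_c(\mathbb R^n\setminus L)$, let $P_\phi$ be the bounded model solution equal to $\phi$ at time $-1$. It is given by the heat kernel, with odd reflection on each side if $j\geq1$. Hermite functions are linearly independent on open sets. So there is an $N_\mu$-dimensional space $E$ of such $\phi$ for which $\|P_\phi\|_r=O(r^\mu)$ only when $\phi=0$.

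Let $r_k\to0$. For large $k$, every $\phi(\cdot/r_k)$ with $\phi\in E$ is supported in the water at time $-r_k^2$. By Lemmas 6.1 and 6.2, there are linear maps $E\to\mathcal Y$, $\phi\mapsto h$, with two properties. First, $V_h$ is within $\|\phi\|_\infty/k$ of $\phi(\cdot/r_k)$ at time $-r_k^2$. Second, $|V_h|\le\|\phi\|_\infty/k$ on $\partial\Omega$ at all later times.

If the codimension were less than $N_\mu$, some $\phi_k$ of norm one would be sent into $\mathcal Y_\mu$. By the maximum principle, the corresponding functions $V_h(r_kx,r_k^2t)$ are bounded for $t\ge-1$. By Lemma 3.2, a subsequence converges to $P_\phi$, where $\phi=\lim\phi_k\ne0$. Lemma 6.3 gives $\|P_\phi\|_r\le Cr^\mu$, a contradiction. ∎

Let $\gamma=s^m\xi+\dots$ be a singular arc of order $K$. We say that $V$ is *compatible with $\gamma$* if the following holds for all $i<mK$ and all $\varepsilon>0$, as $\rho\to0$.

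- *Lower strata.* For a fixed unit vector $e\perp L$, the coefficient of $s^i$ in $V(\gamma(s)+\rho e,-\rho^2)$ is $O(\rho^{1-\varepsilon})$.
- *Top stratum.* There is a polynomial $\sigma(s)$, the same for both signs and all $i$, such that the coefficient of $s^i$ in $(V+\sigma(s)\partial_nu)(\gamma(s)\pm\rho e_n,-\rho^2)$ is $O(\rho^{2-\varepsilon})$.

These conditions are linear in $V$. Let $\mathcal Y^\gamma$ be the space of $h\in\mathcal Y$ for which $V_h$ is compatible with $\gamma$.

**Proposition 6.5.** *The codimension of $\mathcal Y^\gamma$ in $\mathcal Y$ is at least $K-1$.*

*Proof.* Fix $0<\varepsilon_1<\dots<\varepsilon_{K+1}<\frac12$. Put $\mu_d=d-\varepsilon_d$ for $d\geq1$ and $\mu_0=0$, and write $\mathcal Z_d=\mathcal Y^\gamma\cap\mathcal Y_{\mu_d}$.

• *Step 1.* For $K-1$ values of $d\le K$, we find a functional $\mathfrak l_d$ that is nonzero on $\mathcal H_d$ and satisfies

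$$\mathfrak l_d\big(V_h(\rho\,\cdot,\rho^2\cdot)\big)=O(\rho^{d+1-\varepsilon_d})\qquad\text{for all }h\in\mathcal Z_d.\tag{6.1}$$

For such $h$, interior estimates bound the spatial derivatives of $V=V_h$ of order $l$ by $C\rho^{\mu_d-l}$ at the points used above.

In the lower strata, let $1\le d\le K-1$. The coefficient of $s^{md}$ is $\partial_\xi^dV/d!$ plus derivatives of lower order. So compatibility gives $\partial_\xi^dV(\rho e,-\rho^2)=O(\rho^{1-\varepsilon_d})$. We take $\mathfrak l_d(P)=\partial_\xi^dP(e,-1)$.

In the top stratum, let $2\le d\le K$. Here $\xi\perp e_n$, by (5.1). For $i<m(d-1)$, the contribution of $V$ to the coefficient of $s^i$ is $O(\rho^{2-\varepsilon_d})$. Since $\partial_nu(\pm\rho e_n,-\rho^2)=\pm\rho+O(\rho^2)$, it follows inductively that $\sigma(s)=O(s^{m(d-1)})$. Now add the two conditions of order $m(d-1)$. The terms containing $\sigma$ cancel up to $O(\rho^2)$. This gives (6.1) with
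$$\mathfrak l_d(P)=\sum_\pm\partial_\xi^{d-1}P(\pm e_n,-1).$$
This functional does not vanish on $|x_n|$ times the caloric extension of $(\xi\cdot x)^{d-1}$.

• *Step 2.* Let $\mathcal H_d'=\mathcal H_d\cap\ker\mathfrak l_d$ for the values of $d$ in Step 1, and $\mathcal H_d'=\mathcal H_d$ for the other $d\le K$. We claim that
$$\dim(\mathcal Z_d/\mathcal Z_{d+1})\le\dim\mathcal H_d'.$$

Let $E\subset\mathcal Z_d$ be a subspace of dimension $\dim\mathcal H_d'+1$. For each small $r$, choose a unit vector $h_r\in E$ such that $V_{h_r}$ is orthogonal to $\mathcal H_d'$ in $L^2(Q_r)$. Let
$$M_r=\max_{r\le r'\le r_0}(r')^{-\mu_{d+1}}\|V_{h_r}\|_{r'}.$$
If $M_r$ stays bounded along a sequence $r\to0$, then a limit of the $h_r$ is a nonzero element of $E\cap\mathcal Z_{d+1}$. This proves the claim.

Suppose instead that $M_r\to\infty$. The maximizing radii $r'$ then tend to zero. Rescale at $r'$ and normalize. By Lemma 3.2 we obtain a nonzero model solution $P$. It is bounded by $R^{\mu_{d+1}}$ in $Q_R$ for all $R>R_0:=\lim r/r'$. By Lemma 6.3 it is also bounded by $CR^{\mu_d}$ in $Q_R$ for $R\le1$. Hence $P\in\mathcal H_d$.

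If $R_0=0$, then $P=0$, because $\mu_{d+1}>d$. If $R_0>0$, then $P$ is orthogonal to $\mathcal H_d'$. It also belongs to $\mathcal H_d'$, by (6.1) and the inequality $\mu_{d+1}<d+1-\varepsilon_d$. So again $P=0$. Both cases are contradictory.

• *Step 3.* Put $\mu=\mu_{K+1}$. Summing Step 2 over $d\le K$ gives $\dim(\mathcal Y^\gamma/\mathcal Z_{K+1})\le N_\mu-(K-1)$. On the other hand, Lemma 6.4 gives $\dim(\mathcal Y/\mathcal Z_{K+1})\ge N_\mu$. The proposition follows. ∎

## 7. Proof of the main results

*Proof of Theorem 1.2.* Let $K=N+1$. Let $\mathcal A$ be the set of pairs $(g,z)$ such that $z$ is a non-isolated singular point of $u^g$.

• *Step 1: a countable partition.* To each pair in $\mathcal A$ we assign:

- an index $j$ with $(g,z)\in\mathcal S_j$;
- if $j\ge1$, a unit normal to $L$, which labels the two ends, and a cap containing it, taken from a fixed finite cover of the sphere by small caps;
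- the dimensions of the spaces $\mathcal T_i$, $i\le K$, for each end;
- an integer $m$ that is the leading exponent of some singular arc of order $K$. It exists by Corollary 5.2.

Let $\mathcal T$ be the point of a Grassmannian, or of a product of two Grassmannians, given by the spaces $\mathcal T_K$ of the ends. Once the data above are fixed, being a singular arc is a semialgebraic condition on $(\mathcal T,\gamma)$. By semialgebraic choice and stratification [BCR98], we can select an arc $\gamma=\gamma(\mathcal T)$ that is a $C^1$ function of $\mathcal T$ on each of finitely many strata.

By Proposition 6.5, some $N$ of the $h_i$ span an $N$-dimensional space $F$ with $F\cap\mathcal Y^\gamma=\{0\}$. For each such $F$, fix a continuous projection $\pi$ onto it.

We split $\mathcal A$ into countably many pieces, on each of which the assigned data, the stratum and $F$ are constant.

• *Step 2: a cone condition.* We claim that each $(g,z)$ in a piece has a neighbourhood in that piece, and a constant $C$, such that every $(g',z')$ in the neighbourhood satisfies

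$$\|\pi(g'-g)\|\le C\big(\|(1-\pi)(g'-g)\|+|z'-z|\big).\tag{7.1}$$

Suppose not. Then there is an admissible sequence in the piece for which, with $d_k=\|g_k-g\|+|z_k-z|$,
$$(g_k-g)/d_k\to h\in F\setminus\{0\},\qquad(z_k-z)/d_k\to0 .$$
By Proposition 4.5, the selected arcs satisfy $|\gamma_k-\gamma|\le Cd_k$. Passing to a subsequence, $(\gamma_k-\gamma)/d_k\to\dot\gamma$.

Apply the second part of Proposition 4.5 to $P_i^{\gamma_k}$ and $P_i^\gamma$, divide by $d_k$, and use Lemma 6.1. We find that, for each end $v$, the coefficients of order less than $mK$ of

$$\big(V_h+\dot\gamma(s)\cdot\nabla v\big)\big((\gamma(s),0)+\cdot\big)\tag{7.2}$$

are good.

In the lower strata, the coefficients of $\nabla u((\gamma(s),0)+\cdot)$ are the functions $\nabla P_i^\gamma u$, which are $\lesssim\rho$. So $V_h$ is compatible with $\gamma$.

In the top stratum, differentiate the family in Lemma 4.6 with respect to $y_l$, $l<n$. This shows that $\partial_lv^\pm+\partial_l\hat\eta^\pm\,\partial_nv^\pm$ has good coefficients along the formal sheet. By (5.1), modulo $s^{mK}$ the arc lies on both sheets and $\nabla'\hat\eta^+=\nabla'\hat\eta^-$ along it. So in (7.2) we may replace $\dot\gamma\cdot\nabla v^\pm$ by $\sigma(s)\,\partial_nv^\pm$, where
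$$\sigma=\dot\gamma_n-\sum_{l<n}\dot\gamma_l\,\partial_l\hat\eta^+(\gamma_1,\dots,\gamma_{n-1},0)\mod s^{mK}$$
is the same for both signs. Again $V_h$ is compatible with $\gamma$.

In either case $h\in F\cap\mathcal Y^\gamma=\{0\}$, a contradiction. This proves (7.1).

• *Step 3: conclusion.* The ambient space is separable. So we can split each piece into countably many sets on each of which (7.1) holds for all pairs of points, with a single constant. On such a set, $\pi g$ is a Lipschitz function of $(g-\pi g,z)$. Extending this function to a Lipschitz map on $\ker\pi\times\mathbb R^{n+1}$, we obtain (1.3). ∎

*Proof of Theorem 1.1.* Choose $N>\dim\mathcal P+n+1$, and fix one of the sets (1.3). Let $\mathcal B$ be the set of $h$ such that $g+h$ belongs to it for some $g\in\mathcal P$. Since $\mathcal P\times\mathbb R^{n+1}$ is $\sigma$-compact, $\mathcal B$ is a countable union of closed sets.

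Fix $h'=h-\pi h$. If $h\in\mathcal B$, then $\pi h$ lies in the image of $\mathcal P\times\mathbb R^{n+1}$ under the Lipschitz map
$$(g,z)\mapsto\Psi(h'+g-\pi g,z)-\pi g .$$
This image has Hausdorff dimension less than $N$, so it is Lebesgue null in $F$. Conditioning on the coefficients of the $h_i$ that are not among the $N$ spanning $F$, we see that $\mathcal B$ has probability zero.

By Theorem 1.2, almost surely no $g+h$ with $g\in\mathcal P$ belongs to $\mathcal N$. For each such datum, all singular points are isolated. The singular set is closed, so by Lemma 2.4 its intersection with $\Omega\times[\delta,T-\delta]$ is compact. It is therefore finite. ∎
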